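\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{col}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\MM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\GHilb}{G\text{-}\mathrm{Hilb}(\C^n)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\ord}{ord}
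\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{$G$-graphs and smoothness\\ of crepant $G$-Hilbert schemes in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G\subset\SL(n,\C)$ be a finite subgroup and let $Y$ be the normalisation of the main component of $\GHilb$. We prove, for every $n$ and every $G$, that $Y$ is nonsingular away from its divisors of positive discrepancy. In particular, if $Y$ is crepant then it is a resolution. This happens exactly when $Y$ has as many exceptional divisors as $G$ has junior classes. The same holds for the moduli spaces of $G$-constellations with generic stability, and a singular minimal model of $\C^n/G$ carries no flat family of $G$-constellations extending the free orbits. For $G\subset\GL(n,\C)$ the singularities of $Y$ lie in the base locus of the canonical system. As an application we show that an abelian group $G\subset\SL(n,\C)$ has at least $|G|$ $G$-graphs, with equality if and only if the whole scheme $\GHilb$ is a crepant resolution.
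\end{abstract}

\section{Introduction}

The $G$-Hilbert scheme of Ito and Nakamura \cite{IN96} was proposed as a preferred resolution of a quotient singularity $\C^n/G$, on which to realise the McKay correspondence. In low dimension it plays this role. It is the minimal resolution for small subgroups of $\GL(2,\C)$ \cite{Ish02}, and a crepant resolution for subgroups of $\SL(3,\C)$ \cite{Nak01,BKR01}. Moreover, every projective crepant resolution in dimension three is a moduli space of $G$-constellations \cite{CI04,Yam2}.

Beyond dimension three the main component can be discrepant, singular or not normal \cite{ChR04,Sat19,CMT07}, and there are two general approaches to its smoothness. The first is to list the $G$-graphs and compute their charts one family of groups at a time. This was done by Nakamura \cite{Nak01} for abelian subgroups of $\SL(3,\C)$, by Nolla de Celis \cite{NdC} for binary dihedral subgroups of $\GL(2,\C)$, and by K\c{e}dzierski \cite{Ked11} and Kaijima \cite{Kai26} for canonical abelian quotient threefolds. The second is the homological argument of Bridgeland, King and Reid \cite{BKR01}. It requires the fibre product of the main component with itself over $\C^n/G$ to have dimension at most $n+1$. For $n\geq4$ this excludes every case with a compact exceptional divisor. In this paper we show that, for any group in any dimension, smoothness of the normalised main component follows from crepancy alone.

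The idea is that a $G$-graph turns the coordinates $x_1,\ldots,x_n$ into commuting matrices $X_1,\ldots,X_n$ of functions on its chart. The volume form $dx_1\wedge\cdots\wedge dx_n$ is then, up to a constant, the antisymmetrised trace of $dX_1\wedge\cdots\wedge dX_n$. So it is a K\"ahler differential on the chart, also at the singular points, and a normal variety whose canonical sheaf is generated by a single K\"ahler differential is nonsingular. Both steps have classical origins. The first is a matrix version of the trace of a differential form along a finite flat family (see \cite{Ang81}, and compare the forms on moduli spaces in \cite{KuM09}). The second rests on Zariski's lemma on derivations \cite{Lip65}, and is close to \cite[Proposition 1.8]{dFEI08}. To our knowledge they have not been applied to $G$-Hilb before.

The main result is Theorem \ref{thm:main}. For any finite $G\subset\GL(n,\C)$ and any generic stability condition, the normalised main component $Y$ of the moduli space of $G$-constellations is nonsingular outside the base locus of $|K_Y|$. For $G\subset\SL(n,\C)$ we deduce in Theorem \ref{thm:SL} that the complement of the discrepant divisors is a nonsingular open subset of a terminal crepant model of $\C^n/G$. Corollary \ref{col:crepant} then reduces the question of whether $Y$ is a crepant resolution to a count of divisors. Corollary \ref{col:minimal} shows that the tautological sheaves detect every singular point of a minimal model. In particular the Craw--Ishii conjecture \cite{CI04} cannot be extended to any singular minimal model.

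For abelian groups we obtain a criterion for the full scheme $\GHilb$, with no normalisation and no choice of component. Theorem \ref{thm:count} bounds the number of $G$-graphs from below by a volume and determines when equality holds. For $G\subset\SL(n,\C)$ it says that $\GHilb$ is a crepant resolution if and only if there are exactly $|G|$ $G$-graphs.

What we extend to all dimensions is the smoothness statement of \cite{BKR01}, with crepancy as the hypothesis. We do not prove the derived McKay correspondence for $n\geq4$. Nor do we prove, for non-abelian groups, that a crepant main component is normal or that it meets no other component.

The contents are as follows. Section \ref{sec:background} fixes the notation and recalls the results we use. Section \ref{sec:trace} proves the trace formula and Section \ref{sec:smooth} the smoothness theorem. Section \ref{sec:SL} treats subgroups of $\SL(n,\C)$, and in Section \ref{sec:count} we count the $G$-graphs of abelian groups.

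\section{Background on $G$-Hilb and $G$-constellations}\label{sec:background}

Let $G\subset\GL(n,\C)$ be a finite subgroup. We write $S=\C[x_1,\ldots,x_n]$ and $X=\C^n/G=\Spec S^G$. We denote by $L$ and $K$ the fraction fields of $S$ and $S^G$. Then $L=S\otimes_{S^G}K$ is a Galois extension of $K$ with group $G$. Points are closed points. Differentials are taken over $\C$, and $\Omega^n_B$ is the $n$-th exterior power of the module of K\"ahler differentials of a ring $B$.

Put $dx=dx_1\wedge\cdots\wedge dx_n$. An {\em invariant form} is a $G$-invariant element $\eta=f\,dx$ with $f\in S$. We regard it as an element of $\Omega^n_K=(\Omega_L^n)^G$.

\begin{defn}\label{defn:family}
A {\em model} of $X$ is a normal variety $Y$ with a birational morphism $\pi\colon Y\to X$. A {\em family} on $Y$ is a coherent sheaf $\FF$ of $\OO_Y\otimes_{S^G}S$-modules which has positive rank over $\OO_Y$. The family is {\em flat} if it is locally free over $\OO_Y$.
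\end{defn}

The natural families of $G$-constellations of Logvinenko \cite{Log08} are flat families in this sense.

A nonzero invariant form $\eta$ defines a canonical Weil divisor $\Div_Y(\eta)$ on any model. Suppose that $\pi$ is proper. Then every section of $\omega_Y=\OO_Y(K_Y)$ is an invariant form, because it is regular in codimension one on $X$ and so its pullback to $\C^n$ is regular. The {\em base locus} of $|K_Y|$ is the intersection of the supports of all effective canonical divisors.

A {\em $G$-constellation} is a $G$-equivariant $S$-module which is isomorphic to the regular representation. For a generic stability condition $\theta$ there is a fine moduli space $\MM_\theta$ of $\theta$-stable $G$-constellations \cite{Kin94,CI04}. The closure of the locus of free orbits is its {\em main component}, which is projective and birational over $X$. We denote the normalisation of the main component by $Y_\theta$. The universal constellation pulls back to a flat family on $Y_\theta$. Indeed, it is locally free, and $S^G$ acts on it through $\OO_{Y_\theta}$ because it does so at the generic point.

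When $\theta$ is positive on the nontrivial irreducible representations, $\MM_\theta$ is the scheme $\GHilb$ of $G$-clusters \cite{INa00}. A {\em $G$-graph} $\Gamma$ \cite{Nak01,NdC} is a distinguished set of $|G|$ polynomials, and $U_\Gamma\subset\GHilb$ is the open subscheme of clusters $\mathcal Z$ for which $\Gamma$ is a basis of $\OO_{\mathcal Z}$. The combinatorial conditions on $\Gamma$ are only needed in Section \ref{sec:count}, where we recall them.

If $G\subset\SL(n,\C)$ then $dx$ generates $\omega_X$ and $X$ has canonical singularities. The {\em discrepancy} of a prime divisor $E$ over $X$ is $a(E)=\ord_E(dx)\geq0$. We call $E$ {\em crepant} if $a(E)=0$ and {\em discrepant} otherwise. A model is {\em crepant} if all its prime divisors are. An element of $G$ with eigenvalues $e^{2\pi i\alpha_j}$, $0\leq\alpha_j<1$, is {\em junior} if $\sum\alpha_j=1$.

\begin{thm}[\cite{IR96}]\label{thm:IR}
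For $G\subset\SL(n,\C)$, the exceptional crepant prime divisors over $X$ are in bijection with the conjugacy classes of junior elements of $G$.
\end{thm}

\section{A trace formula for invariant forms}\label{sec:trace}

\begin{defn}
Let $B$ be a commutative $\C$-algebra, let $X_1,\ldots,X_n$ be commuting $r\times r$ matrices over $B$, and let $f\in S$. We set
\[
\tau_f(X_1,\ldots,X_n)=\sum_{\lambda\in\mathfrak S_n}\sgn(\lambda)\,
\tr\big(f(X_1,\ldots,X_n)\,dX_{\lambda(1)}\wedge\cdots\wedge dX_{\lambda(n)}\big)\in\Omega^n_B,
\]
where $dX_i$ is the matrix of differentials of the entries of $X_i$.
\end{defn}

The matrices $dX_i$ depend on the choice of basis. The next lemma shows that, in the diagonalisable case, $\tau_f$ depends only on the eigenvalues.

\begin{lem}\label{lem:trace}
Let $X_1,\ldots,X_n$ be $r\times r$ matrices over $L$ which are simultaneously diagonalisable, with joint eigenvalues $p_a=(p_{a1},\ldots,p_{an})\in L^n$ for $a=1,\ldots,r$. Then
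\[
\tau_f(X_1,\ldots,X_n)=n!\sum_{a=1}^r f(p_a)\,dp_{a1}\wedge\cdots\wedge dp_{an}.
\]
\end{lem}

\begin{proof}
Write $X_i=hD_ih^{-1}$ with $D_i$ diagonal, and put $A=h^{-1}dh$. Then $dX_i=h\Theta_ih^{-1}$, where $\Theta_i=dD_i+AD_i-D_iA$. The entries of $\Theta_i$ are
\[
(\Theta_i)_{aa}=dp_{ai},\qquad (\Theta_i)_{ab}=(p_{bi}-p_{ai})A_{ab}\quad\text{for }a\neq b.
\]
Conjugation by $h$ does not change the trace, so
\[
\tau_f=\sum_{a_0,\ldots,a_n}f(p_{a_0})\sum_{\lambda\in\mathfrak S_n}\sgn(\lambda)\,
(\Theta_{\lambda(1)})_{a_0a_1}\wedge\cdots\wedge(\Theta_{\lambda(n)})_{a_{n-1}a_n},
\]
where the first sum runs over the sequences with $a_n=a_0$.

Fix such a sequence and let $J=\{k:a_{k-1}\neq a_k\}$. Suppose that $J$ is not empty. In the inner sum, group together the permutations $\lambda$ which agree outside $J$. The terms of one group are multiples of the same $n$-form, whose $k$-th factor is $A_{a_{k-1}a_k}$ for $k\in J$ and $dp_{a_k\lambda(k)}$ for $k\notin J$. The sum of their coefficients is, up to sign, a maximal minor of the $|J|\times n$ matrix with rows $p_{a_k}-p_{a_{k-1}}$, $k\in J$. These rows add up to $p_{a_n}-p_{a_0}=0$, so the minor vanishes.

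Hence only the constant sequences contribute, and the sequence $(a,\ldots,a)$ contributes $n!\,f(p_a)\,dp_{a1}\wedge\cdots\wedge dp_{an}$.
\end{proof}

\begin{prop}\label{prop:kahler}
Let $\FF$ be a family of rank $r$ on a model $Y$. Let $B=\OO_{Y,y}$ be the local ring of a point, and let $\eta=f\,dx$ be an invariant form.
\begin{itemize}
\item[(i)] Suppose that $\FF_y$ is free over $B$, and let $X_i$ be the matrix of $x_i$ in any basis. Then $\tau_f(X_1,\ldots,X_n)=n!\,r\,\eta$ in $\Omega^n_K$.
\item[(ii)] Suppose that $\FF_y$ has finite projective dimension over $B$. Then $\eta$ lies in the image of $\Omega^n_B\to\Omega^n_K$.
\end{itemize}
\end{prop}

\begin{proof}
The generic fibre $\FF_y\otimes_BK$ is a vector space over $L$ of dimension $r/|G|$. Since $L\otimes_KL\cong\prod_{g\in G}L$, the operators $x_i$ on it become diagonal over $L$. Their joint eigenvalues are $(gx_1,\ldots,gx_n)$ for $g\in G$, each with multiplicity $r/|G|$. For these eigenvalues we have
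\begin{equation}\label{eq:sum}
\sum_{a=1}^rf(p_a)\,dp_{a1}\wedge\cdots\wedge dp_{an}=\frac r{|G|}\sum_{g\in G}g\eta=r\eta .
\end{equation}
As $\Omega_K^n$ embeds in $\Omega^n_L$, part (i) follows from Lemma \ref{lem:trace}.

For (ii), let $q_i$ be the minimal polynomial of $x_i$ over $K$. It is monic with coefficients in $S^G$, and it splits into distinct linear factors over $L$. The algebra
\[
B'=B[t_1,\ldots,t_n]/\big(q_1(t_1),\ldots,q_n(t_n)\big)
\]
is finite and free over $B$, and $B'\otimes_BL$ is a product of copies of $L$. Letting $t_i$ act as $x_i$ makes $\FF_y$ a $B'$-module.

Let $d$ be the projective dimension of $\FF_y$ over $B$. Truncating a resolution by finite free $B'$-modules gives an exact sequence of $B'$-modules
\[
0\to P_d\to\cdots\to P_0\to\FF_y\to0
\]
in which every $P_j$ is free over $B$. Choose a basis of $P_j$, and let $\tau_j\in\Omega^n_B$ be the form $\tau_f$ of the matrices of $t_1,\ldots,t_n$. These matrices are simultaneously diagonalisable over $L$, so Lemma \ref{lem:trace} applies to each $\tau_j$. Multiplicities of joint eigenvalues are additive in exact sequences. Therefore (\ref{eq:sum}) gives $\sum_j(-1)^j\tau_j=n!\,r\,\eta$ in $\Omega^n_K$.
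\end{proof}

Over a chart $U_\Gamma$ we may take $\Gamma$ as the basis in part (i). The entries of $X_i$ are then the coefficients of the equations which express $x_i\gamma$, for $\gamma\in\Gamma$, in terms of $\Gamma$.

\begin{exa}
Let $G=\frac12(1,1)$ and $\Gamma=\{1,x\}$, with equations $x^2=a$ and $y=bx$. Then
\[
X_1=\begin{pmatrix}0&a\\1&0\end{pmatrix},\qquad X_2=\begin{pmatrix}0&ab\\b&0\end{pmatrix},
\]
and $\tau_1(X_1,X_2)=2\,da\wedge db=4\,dx\wedge dy$.
\end{exa}

\section{Smoothness outside the canonical base locus}\label{sec:smooth}

We first give the form of Zariski's lemma that we need.

\begin{lem}\label{lem:zariski}
Let $y$ be a point of a normal variety $Y$ of dimension $n$, and let $B=\OO_{Y,y}$. Let
\[
\eta=\sum_jb_j\,d\xi_{j1}\wedge\cdots\wedge d\xi_{jn},\qquad b_j,\xi_{ji}\in B,
\]
be a nonzero rational form with $y\notin\Supp\Div_Y(\eta)$. Then $Y$ is nonsingular at $y$, and for some $j$ the functions $\xi_{ji}-\xi_{ji}(y)$, $i=1,\ldots,n$, are local coordinates.
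\end{lem}

\begin{proof}
For every prime $\mathfrak p\subset B$ of height one, $\Omega^1_{B_{\mathfrak p}}$ is free of rank $n$ and $\eta$ generates $\Omega^n_{B_{\mathfrak p}}$. So the ratios $c_j=d\xi_{j1}\wedge\cdots\wedge d\xi_{jn}/\eta$ belong to $\bigcap B_{\mathfrak p}=B$. Since $\sum b_jc_j=1$, some $c_j$ is a unit. Put $\xi_i=\xi_{ji}-\xi_{ji}(y)$ for this $j$.

The forms $d\xi_1,\ldots,d\xi_n$ are a basis of every $\Omega^1_{B_{\mathfrak p}}$. Thus the commuting derivations $\partial_i=\partial/\partial\xi_i$ of the function field preserve every $B_{\mathfrak p}$, and therefore they preserve $B$. The Taylor expansion
\[
b\longmapsto\sum_{\alpha\in\N^n}\frac{(\partial^\alpha b)(y)}{\alpha!}\,t^\alpha
\]
is a local homomorphism $B\to\C[[t_1,\ldots,t_n]]$ which sends $\xi_i$ to $t_i$. It extends to a surjection $\widehat B\to\C[[t_1,\ldots,t_n]]$. By the analytic normality of normal varieties, $\widehat B$ is a domain of dimension $n$, so this surjection is an isomorphism.
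\end{proof}

\begin{prop}\label{prop:smooth}
Let $\FF$ be a family on a model $Y$, and let $y$ be a point at which $\FF$ has finite projective dimension over $\OO_Y$. Suppose that $y\notin\Supp\Div_Y(\eta)$ for some nonzero invariant form $\eta$. Then $Y$ is nonsingular at $y$.

If moreover $\FF_y$ is free then, in any basis, $n$ of the entries of the matrices of $x_1,\ldots,x_n$ give local coordinates at $y$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:kahler}(ii) the form $\eta$ satisfies the hypotheses of Lemma \ref{lem:zariski}. In the free case, Proposition \ref{prop:kahler}(i) allows us to take all the $\xi_{ji}$ among the matrix entries.
\end{proof}

\begin{thm}\label{thm:main}
Let $G\subset\GL(n,\C)$ be any finite subgroup and let $\theta$ be generic. Outside the base locus of $|K_{Y_\theta}|$, the variety $Y_\theta$ is nonsingular and the morphism $Y_\theta\to\MM_\theta$ is unramified.
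\end{thm}

\begin{proof}
Let $y$ be a point outside the base locus. Then there is an invariant form whose divisor does not pass through $y$. Proposition \ref{prop:smooth}, applied to the universal family $\FF$, shows that $y$ is nonsingular.

Suppose that a nonzero tangent vector $v$ at $y$ maps to zero in the tangent space of $\MM_\theta$. It corresponds to a surjection $\OO_{Y_\theta,y}\to\C[\varepsilon]/(\varepsilon^2)$ over which $\FF$ is the trivial deformation of its fibre. So over $\C[\varepsilon]/(\varepsilon^2)$ there is a basis in which the matrices of the $x_i$ are constant. Lift it to a basis of $\FF_y$. In this basis $v$ annihilates the differentials of all the matrix entries, which contradicts the second part of Proposition \ref{prop:smooth}.
\end{proof}

For $G$-Hilb the base locus is a divisor, so the hypothesis can be checked in codimension one.

\begin{col}\label{col:fixed}
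Let $Y$ be the normalisation of the main component of $\GHilb$, and let $F$ be the fixed part of $|K_Y|$. Then $Y\setminus\Supp F$ is nonsingular. At any of its points lying over a chart $U_\Gamma$, there are $n$ coefficients of the equations of $\Gamma$ which give local coordinates.
\end{col}

\begin{proof}
The polynomials $f$ for which $f\,dx$ is invariant are the semi-invariants of one character $\chi$. The universal cluster on $Y$ is a locally free quotient of $\OO_Y\otimes_{S^G}S$ of rank $|G|$, so it is the subsheaf $\OO_Y\cdot S$ of $L$. Its $\chi$-isotypic part is invertible.

Hence the invariant forms generate an invertible subsheaf of $\Omega^n_K$. This subsheaf is contained in $\omega_Y$ by Proposition \ref{prop:kahler}, and so it is equal to $\omega_Y(-F)$. At each point it is generated by a single invariant form. Thus the base locus is $\Supp F$, and Proposition \ref{prop:smooth} applies.
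\end{proof}

\begin{exa}
Let $G\subset\SL(2,\C)$ be the binary dihedral group of order $8$. Take the $G$-graph $\{1,x,y,x^2\pm y^2,y^3,-x^3,x^4-y^4\}$ from \cite{NdC}, which is represented by the ideal $I=\langle xy,x^4+y^4\rangle$. Two of its equations are $xy=b(x^4-y^4)$ and $x^4+y^4=c$. A direct calculation gives
\[
db\wedge dc=-4\,(1+8b^2x^2y^2)\,dx\wedge dy .
\]
The factor in brackets is a unit at $I$, so $b$ and $c$ are local coordinates there.
\end{exa}

\begin{rem}
Singular points do occur inside the base locus. See \cite{Ked11,Kai26} for subgroups of $\GL(3,\C)$ and \cite{Sat19} for subgroups of $\SL(4,\C)$.
\end{rem}

\section{Subgroups of $\SL(n,\C)$}\label{sec:SL}

In this section $G\subset\SL(n,\C)$. The invariant forms are the multiples of $dx$ by elements of $S^G$. So the base locus of $|K_{Y_\theta}|$ is the union of the discrepant divisors of $Y_\theta$. We denote its complement by $Y_\theta^\circ$.

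\begin{lem}\label{lem:centre}
Let $E$ be a prime divisor over $X$. Then the centre of $E$ on $Y_\theta$ has codimension at most $a(E)+1$.
\end{lem}

\begin{proof}
Let $c$ be the codimension of the centre, and realise $E$ on a nonsingular variety $Y'$ with a birational morphism to $Y_\theta$. By Proposition \ref{prop:kahler}, near a general point of the centre $dx$ is a sum of forms $b\,d\xi_1\wedge\cdots\wedge d\xi_n$ with $b$ and the $\xi_i$ regular on $Y_\theta$.

The map $(\xi_1,\ldots,\xi_n)$ sends $E$ to a set of dimension at most $n-c$. So its Jacobian matrix on $Y'$ has rank at most $n-c+1$ at the generic point of $E$. Its determinant therefore vanishes to order at least $c-1$ along $E$. Hence $a(E)\geq c-1$.
\end{proof}

For abelian groups, the centres of divisors on $G$-Hilb are studied by toric methods in \cite{CMKY26}.

\begin{thm}\label{thm:SL}
Let $G\subset\SL(n,\C)$ be a finite subgroup and let $\theta$ be generic.
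\begin{itemize}
\item[(i)] The variety $Y_\theta^\circ$ is nonsingular.
\item[(ii)] Its exceptional prime divisors are in bijection with the junior conjugacy classes of $G$.
\item[(iii)] There is a crepant model $W$, projective over $X$ and with terminal singularities, which contains $Y_\theta^\circ$ as an open subset with complement of codimension at least two.
\end{itemize}
\end{thm}

\begin{proof}
Part (i) is Theorem \ref{thm:main}. By Lemma \ref{lem:centre} every crepant divisor over $X$ is a divisor on $Y_\theta$. So the prime divisors of $Y_\theta^\circ$ are exactly the crepant divisors over $X$, and (ii) follows from Theorem \ref{thm:IR}.

For (iii) we use two results of \cite{BCHM10}. First, $X$ has a projective crepant model $W'$ which is $\Q$-factorial and terminal. Its prime divisors are again exactly the crepant divisors over $X$. Second, a klt pair which is projective and birational over $X$ has a log canonical model over $X$.

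Let $H$ be an effective very ample divisor on $Y_\theta$ and let $H'$ be its strict transform on $W'$. The pair $(W',\epsilon H')$ is klt for small rational $\epsilon>0$, and $K_{W'}=0$. Thus its log canonical model is
\[
W=\Proj\bigoplus_{k\geq0}H^0(W',kH')=\Proj\bigoplus_{k\geq0}H^0(Y^\circ_\theta,kH).
\]
The second equality holds because $W'$ and $Y_\theta^\circ$ have the same prime divisors. Every prime divisor of $W$ is one of $W'$, so $W$ is crepant.

The restriction of $H$ to $Y_\theta^\circ$ is ample, so the natural map $Y_\theta^\circ\to W$ is an open immersion \cite[4.5.2]{EGA2}. Therefore the prime divisors of $W$ are all the crepant divisors, and each of them meets $Y^\circ_\theta$. This shows that $W$ is terminal and that $W\setminus Y_\theta^\circ$ contains no divisor.
\end{proof}

\begin{col}\label{col:crepant}
Let $G\subset\SL(n,\C)$ be a finite subgroup and let $\theta$ be generic. The following are equivalent.
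\begin{itemize}
\item[(i)] $Y_\theta$ is a crepant resolution of $\C^n/G$.
\item[(ii)] $K_{Y_\theta}$ is $\Q$-Cartier and nef over $\C^n/G$.
\item[(iii)] $Y_\theta$ has no discrepant divisor.
\item[(iv)] The number of exceptional prime divisors of $Y_\theta$ is the number of junior conjugacy classes of $G$.
\end{itemize}
\end{col}

\begin{proof}
Clearly (i) implies (ii). The canonical divisor $\Div_{Y_\theta}(dx)$ is effective and exceptional, so (ii) implies (iii) by the negativity lemma \cite[Lemma 3.39]{KoM98}. Theorem \ref{thm:SL}(i) shows that (iii) implies (i), and Theorem \ref{thm:SL}(ii) shows that (iii) and (iv) are equivalent.
\end{proof}

The method also applies to models which are not given as moduli spaces. For $\rho\in\Irr G$ let $S_\rho=(S\otimes\rho^*)^G$. The {\em tautological sheaves} on a model $\pi\colon Y\to X$ are $\mathcal R_\rho=\pi^*S_\rho/\text{torsion}$.

\begin{col}\label{col:minimal}
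Let $Y$ be any crepant model of $X$, for instance a minimal model.
\begin{itemize}
\item[(i)] A point $y\in Y$ is nonsingular if and only if every $\mathcal R_\rho$ has finite projective dimension at $y$.
\item[(ii)] If $Y$ carries a flat family then it is nonsingular.
\end{itemize}
\end{col}

\begin{proof}
We have $\Div_Y(dx)=0$, so (ii) follows from Proposition \ref{prop:smooth}. The same proposition, applied to the family $\OO_Y\cdot S=\bigoplus\mathcal R_\rho\otimes\rho$, gives one implication in (i). The other holds because regular local rings have finite global dimension.
\end{proof}

\begin{rem}
Some singular minimal models of abelian quotients are normalisations of coarse moduli spaces of $G$-constellations \cite[\S6]{Yam1}. By Corollary \ref{col:minimal}(ii) such a description can never use a generic stability condition.
\end{rem}

\section{Counting $G$-graphs of abelian groups}\label{sec:count}

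Let $G\subset\GL(n,\C)$ be a finite diagonal subgroup, and identify Laurent monomials with their exponents. Let $M\subset\Z^n$ be the lattice of invariant monomials and $N\supset\Z^n$ its dual. We write $e_1,\ldots,e_n$ for the standard basis and $\one=(1,\ldots,1)$.

Here a {\em $G$-graph} is a subset $\Gamma\subset\N^n$ which contains the divisors of each of its monomials and maps bijectively onto $\Z^n/M$. The $G$-graphs correspond to the monomial $G$-clusters, which are the torus fixed points of $\GHilb$. The charts $U_\Gamma$ cover $\GHilb$, because the standard monomials of any cluster for a term order form a $G$-graph.

Given $\Gamma$, every $u\in\Z^n$ can be written uniquely as
\[
u=\gamma(u)+s(u),\qquad\gamma(u)\in\Gamma,\quad s(u)\in M.
\]
We define
\[
\sigma(\Gamma)=\{w\in N_\R:\langle w,s(u)\rangle\geq0\text{ for all }u\in\N^n\},\qquad
\kappa_\Gamma=\one+\gamma(-\one)\in M.
\]

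\begin{thm}[{\cite[Theorem 2.11]{Nak01}, \cite[Theorem 5.2]{CMT07}}]\label{thm:fan}
The normalisation $Y$ of the main component of $\GHilb$ is a toric variety. Its fan is supported on $\R^n_{\geq0}$, and its maximal cones are the cones $\sigma(\Gamma)$ of dimension $n$.
\end{thm}

\subsection{The volume of a $G$-graph}

Put $\delta=dx/(x_1\cdots x_n)$. The invariant forms are spanned by the forms $x^m\delta$, where $m$ runs over the set $M_+$ of elements of $M$ with all entries positive. We normalise the volume on $N_\R$ so that the simplex spanned by a basis of $N$ has volume $1$.

\begin{defn}
Let $\Delta=\{w\in\R^n_{\geq0}:\langle w,m\rangle\leq1\text{ for some }m\in M_+\}$ and $v(G)=\vol(\Delta)$. We say that a $G$-graph $\Gamma$ is {\em basic} if the dual cone $\sigma(\Gamma)^\vee$ is generated by a basis $\xi_1,\ldots,\xi_n$ of $M$ with $\xi_1+\cdots+\xi_n=\kappa_\Gamma$.
\end{defn}

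If $G\subset\SL(n,\C)$ then $\one\in M_+$. In this case $\Delta$ is the simplex spanned by $e_1,\ldots,e_n$, and $v(G)=[N:\Z^n]=|G|$.

In general $\kappa_\Gamma\in M_+$, and for every $m\in M_+$ we have
\begin{equation}\label{eq:kappa}
m-\kappa_\Gamma=s(m-\one)\in\sigma(\Gamma)^\vee .
\end{equation}
So on the toric chart of $Y$ given by an $n$-dimensional cone $\sigma(\Gamma)$, every invariant form is a regular multiple of $x^{\kappa_\Gamma}\delta$. It follows that $\Gamma$ is basic if and only if this chart is nonsingular and does not meet the base locus of $|K_Y|$.

\begin{lem}\label{lem:volume}
If $\sigma=\sigma(\Gamma)$ has dimension $n$ then $\vol(\Delta\cap\sigma)\leq1$, with equality if and only if $\Gamma$ is basic.
\end{lem}

\begin{proof}
Write $\kappa=\kappa_\Gamma$. By (\ref{eq:kappa}) we have $\Delta\cap\sigma=\{w\in\sigma:\langle w,\kappa\rangle\leq1\}$.

Let $B=\C[\sigma^\vee\cap M]$. By Proposition \ref{prop:kahler}, applied at every point of $\Spec B$, the form $x^\kappa\delta$ lies in the image of $\Omega^n_B$. This image is spanned over $\C$ by the forms
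\[
x^{m_0}\,dx^{m_1}\wedge\cdots\wedge dx^{m_n}=\det(m_1,\ldots,m_n)\,x^{m_0+\cdots+m_n}\,\delta,\qquad m_i\in\sigma^\vee\cap M.
\]
Hence $\kappa=m_0+\cdots+m_n$ for some $m_i\in\sigma^\vee\cap M$ with $m_1,\ldots,m_n$ linearly independent. Therefore $\Delta\cap\sigma$ is contained in the simplex
\[
T=\{w:\langle w,m_i\rangle\geq0\text{ for }i=1,\ldots,n,\ \langle w,m_1+\cdots+m_n\rangle\leq1\}.
\]
The volume of $T$ is $1/d$, where $d$ is the index in $M$ of the lattice generated by $m_1,\ldots,m_n$. This gives the inequality.

If equality holds then $d=1$ and $\Delta\cap\sigma=T$. So $m_1,\ldots,m_n$ is a basis of $M$ which generates $\sigma^\vee$, and its sum is $\kappa$. Conversely, if $\Gamma$ is basic then $\Delta\cap\sigma$ is the simplex spanned by the basis dual to $\xi_1,\ldots,\xi_n$.
\end{proof}

\subsection{The chart of a basic $G$-graph}

We now show that the chart of a basic $G$-graph has no nilpotents and meets no other component.

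\begin{lem}\label{lem:chart}
If $\Gamma$ is basic then $U_\Gamma\cong\C^n$ as a scheme.
\end{lem}

\begin{proof}
Order $\Z^n$ by the cone generated by the $e_i$, written $\leq$. Order $M$ by the cone generated by the $\xi_j$, written $\preceq$. Put $\kappa=\kappa_\Gamma=\sum\xi_j$. We have $s(u+m)=s(u)+m$ for $m\in M$, and $s(u)\succeq0$ for $u\in\N^n$.

\smallskip
\noindent{\em Step 1: the map $s$ is simplicial.}
The map $s$ preserves the orders, because
\begin{equation}\label{eq:step}
s(u+e_i)-s(u)=s(\gamma(u)+e_i)\succeq0.
\end{equation}
We also have
\begin{equation}\label{eq:cube}
s(u+\one)\preceq s(u)+\kappa .
\end{equation}
To see this we may assume that $u\in\Gamma$. Then $u'=\gamma(u+\one)+\gamma(-\one)$ lies in $\N^n$ and is congruent to $u$ modulo $M$. Thus $\kappa-s(u+\one)=u'-u=s(u')\succeq0$.

A basis $b_1,\ldots,b_n$ of a lattice determines the Freudenthal triangulation of $\R^n$. Its simplices are the chains of lattice points $u_0<\cdots<u_k\leq u_0+\sum b_i$, for the order defined by the basis. By (\ref{eq:step}) and (\ref{eq:cube}), $s$ is a simplicial map from the triangulation of $e_1,\ldots,e_n$ to the triangulation of $\xi_1,\ldots,\xi_n$.

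\smallskip
\noindent{\em Step 2: every maximal chain is attained.}
Let $\bar s\colon\R^n\to\R^n$ be the piecewise linear extension of $s$. It commutes with the translations by $M$, so $\bar s-\mathrm{id}$ is bounded. For any $p\in\R^n$, Brouwer's theorem gives a fixed point of $z\mapsto p+z-\bar s(z)$. Hence $\bar s$ is surjective, and every $n$-simplex of the target is the image of an $n$-simplex.

In particular, for every ordering $j_1,\ldots,j_n$ of $1,\ldots,n$ there is a chain $u_0<\cdots<u_n$ with
\begin{equation}\label{eq:chain}
u_k-u_{k-1}\in\{e_1,\ldots,e_n\},\qquad s(u_k)=\xi_{j_1}+\cdots+\xi_{j_k}.
\end{equation}
Since $s(u_0)=0$ we have $u_0\in\Gamma$, so the chain lies in $\N^n$.

\smallskip
\noindent{\em Step 3: the coordinate ring has $n$ generators.}
On $U_\Gamma$ the universal cluster satisfies equations $x^u=c_ux^{\gamma(u)}$ for $u\in\N^n$. The scheme $U_\Gamma$ is affine, and its coordinate ring is generated by the entries $c_{u+e_i}$, $u\in\Gamma$, of the multiplication matrices.

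We claim that $c_u$ depends only on $m=s(u)$. Write $m=m^+-m^-$, where $m^\pm\in\N^n$ have disjoint supports. Since $u\geq0$ and $u-m\geq0$, we have $u-m^+=\gamma(u)-m^-\geq0$. Hence $m^-\in\Gamma$ and $x^{m^+}=c_{m^+}x^{m^-}$. Multiplying by $x^{u-m^+}$ gives $c_u=c_{m^+}$, as claimed. We denote this function by $c(m)$, and note that $c(0)=1$.

Multiplying the equation for $x^u$ by $x_i$ gives $c_{u+e_i}=c_u\,c_{\gamma(u)+e_i}$. We apply this along the chains (\ref{eq:chain}) and use (\ref{eq:step}). The result is
\[
c\Big(\sum_{j\in J}\xi_j\Big)=\prod_{j\in J}c(\xi_j)\qquad\text{for every }J\subset\{1,\ldots,n\}.
\]
For $u\in\Gamma$ we have $0\preceq s(u+e_i)\preceq s(u+\one)\preceq\kappa$, so $s(u+e_i)$ is one of these sums. Therefore $c(\xi_1),\ldots,c(\xi_n)$ generate the coordinate ring, and $U_\Gamma$ is a closed subscheme of $\C^n$.

Finally, $U_\Gamma$ contains all the $G$-orbits in $(\C^*)^n$, since the monomials of $\Gamma$ do not vanish on them and have distinct characters. So $U_\Gamma$ has dimension $n$, and it is the whole of $\C^n$.
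\end{proof}

\begin{thm}\label{thm:count}
A finite abelian subgroup $G\subset\GL(n,\C)$ has at least $v(G)$ $G$-graphs. Equality holds if and only if the scheme $\GHilb$ is nonsingular and irreducible and its canonical system is base point free.
\end{thm}

\begin{proof}
By Theorem \ref{thm:fan} and Lemma \ref{lem:volume},
\[
v(G)=\sum_{\sigma\text{ maximal}}\vol(\Delta\cap\sigma)\leq\#\{\text{maximal cones of }Y\}\leq\#\{G\text{-graphs}\}.
\]
If equality holds then every $G$-graph is basic. By Lemma \ref{lem:chart}, $\GHilb$ is covered by copies of $\C^n$, all of which contain $(\C^*)^n/G$. So it is nonsingular and irreducible, and it coincides with $Y$. None of its toric charts meets the base locus.

Conversely, suppose that $\GHilb$ has the stated properties. Then it is equal to $Y$, so the $G$-graphs are in bijection with the torus fixed points of $Y$, and hence with the maximal cones. Every toric chart is nonsingular and misses the base locus, so each term of the sum is $1$.
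\end{proof}

\begin{col}\label{col:count}
A finite abelian subgroup $G\subset\SL(n,\C)$ has at least $|G|$ $G$-graphs. The scheme $\GHilb$ is a crepant resolution of $\C^n/G$ if and only if there are exactly $|G|$ of them.
\end{col}

\begin{proof}
Here $v(G)=|G|$, and the base locus of the canonical system is the union of the discrepant divisors.
\end{proof}

\begin{exa}
(i) Let $G=\frac1k(1,a)$ be small, with $\frac ka=[b_1,\ldots,b_m]$. In the notation of \cite[\S4.1]{NdC}, each of the $m+1$ charts has coordinates $x^s/y^r$ and $y^u/x^v$. Their product $x^{s-v}y^{u-r}$ has positive exponents, so it defines an invariant form which does not vanish on the chart. Thus equality holds in Theorem \ref{thm:count}, and $v(G)=m+1$.

(ii) For $G=\frac1n(1,\ldots,1)\subset\SL(n,\C)$ the $G$-graphs are $\{1,x_i,\ldots,x_i^{n-1}\}$ for $i=1,\ldots,n$. There are $|G|$ of them, so $\GHilb$ is a crepant resolution. For $n\geq4$ this familiar case is already outside the range of \cite{BKR01}.

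(iii) Let $G\cong(\Z/2\Z)^3\subset\SL(4,\C)$ be the group of diagonal matrices of determinant one with entries $\pm1$. A $G$-graph contains one monomial from each of the $8$ complementary pairs of squarefree monomials. There are $4$ graphs which omit a variable. There are $8$ more which contain all the variables and one monomial from each of the $3$ complementary quadratic pairs. Since $12>8$, $G$-Hilb is not a crepant resolution, in agreement with \cite{ChR04}.
\end{exa}

\end{document}
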